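\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\absm}[1]{\operatorname{abs}(#1)}

\title{\bf Linear Fourier Algorithms in Rounded Arithmetic:\\
Optimal Accuracy and Near-Optimality of the FFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how accurately, and at what cost, the discrete Fourier transform of
length $n$ can be computed when each operation commits a relative error of size
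$u$. We allow every linear algorithm, with arbitrary constants, memory and
cancellation. For $n$ a power of two, we show that the best worst-case error of
an algorithm with at most $M\ge n^2$ operations is, to first order in $u$, of
exact order $u(1+\log n/\log\log M)$. Among algorithms of polynomial size, the
classical bound $O(u\log n)$ for the fast Fourier transform (FFT) can therefore
be improved by a factor $\log\log n$, and by no more. For independent errors,
we show that $m$ operations and relative mean-square error $Ku^2$ force
$mK\gtrsim n(\log n/\log\log n)^2$. An algorithm as accurate as the FFT in this
sense needs $\Omega(n\log n/(\log\log n)^2)$ operations, and one with
$n(\log n)^{1-\beta}$ operations is necessarily less accurate. Earlier
trade-offs restrict the constants or the conditioning of the intermediate
states, whereas our hypotheses concern only the error in the output. The main
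tool extends the localization of electrical flows to all complex matrices with
two nonzero entries per row.
\end{abstract}

\section{Introduction}\label{sec:intro}

The discrete Fourier transform underlies much of scientific computing. It is
usually evaluated by the fast Fourier transform (FFT) of \citet{cooley1965},
which is valued for two reasons. It needs only $O(n\log n)$ operations, and it
is very accurate. With unit roundoff $u$, its relative error is $O(u\log n)$ in
the worst case and $O(u\sqrt{\log n})$ in root mean square
\citep{gentleman1966,weinstein1969,schatzman1996}; see also
\citet[Chapter 24]{higham2002} and \citet{johnson2026}. Two questions follow.
Can another algorithm be more accurate? Can an equally accurate algorithm be
faster?

Most work on the cost of the transform assumes exact arithmetic.
\citet{morgenstern1973} proves a lower bound of order $n\log n$ for linear
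algorithms with bounded constants. His argument relies on the large determinant
of the unnormalized transform, and gives nothing for the unitary one. With
unrestricted constants, the FFT is now known to be suboptimal.
\citet{openai2026} gives an algorithm with $O(n(\log n)^{1-10^{-13}})$
operations, and the bound has since been refined \citep[e.g.,][]{yao2026}. A
lower bound of order $n\sqrt{\log n}$ for linear circuits has also been
reported; see the discussion in \citet{qft2026}. Any lower bound close to
$n\log n$ must therefore use an additional property of the algorithm, and
accuracy is the natural candidate.

The work closest to ours is that of Ailon. Using an entropy potential,
\citet{ailon2013} shows that $\Omega(n\log n)$ steps are needed when each step
is a unitary map on two coordinates. \citet{ailon2016} obtains
$\Omega(n\log n/R)$ when all intermediate linear maps have condition number at
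most $R$, and \citet{ailon2015} shows that a fast in-place algorithm must have
many directions of overflow or underflow. More recently, \citet{ailon2026}
considers orthogonal computations whose output contains only a small multiple
of the transform.

These results concern the conditioning of the intermediate states, which is a
different matter from the error in the output. An algorithm with spare memory
can measure its own rounding errors and remove them later. As the next example
recalls, it does so through severe cancellation.

\begin{example}\label{ex:kahan}
The compensated addition of \citet{kahan1965} adds a small term to a large one
in three steps:
\[
t=x_1+\epsilon x_2,\qquad t'=t-x_1,\qquad c=t'-\epsilon x_2 .
\]
In exact arithmetic $c=0$. If the three results are multiplied by $1+\delta_1$,
$1+\delta_2$ and $1+\delta_3$, then to first order the computed values satisfy
\[
\widehat t-\widehat c=x_1+\epsilon x_2-\delta_2\,\epsilon x_2 .
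\]
The error $\delta_1$, committed on the largest number, has disappeared. The
error $\delta_3$ has no effect because it multiplies zero. The second step
cancels by a factor of order $1/\epsilon$, and this is what makes the method
accurate.
\end{example}

Such devices matter for the Fourier transform. In Section~\ref{sec:construct} we
use them to beat the worst-case error bound of the FFT. A lower bound for
general algorithms has to limit what they can achieve.

Trade-offs between cost and accuracy are known for other problems.
\citet{miller1975} shows that a strong componentwise form of stability forces
cubic cost for matrix multiplication. \citet{demmel2006} ask which polynomials
can be evaluated to high relative accuracy in the model that we use. In digital
filter design, \citet{mullis1976} bound roundoff noise from below in terms of
the second-order modes of the filter. As far as we know, neither of our two
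questions has been answered for general linear algorithms.

\subsection{Our contributions}

We settle the first question for linear algorithms in the standard model of
rounding. For $n$ a power of two and $M\ge n^2$, the least first-order
worst-case error attainable with $M$ operations is of order
\[
u\left(1+\frac{\log n}{\log\log M}\right).
\]
For polynomial $M$ this is $u\log n/\log\log n$, and $n^{1+o(1)}$ operations
suffice to attain it.

We answer the second question up to a factor $(\log\log n)^2$. If an algorithm
has $m$ operations and relative mean-square error $Ku^2$, then
\[
mK\gtrsim n\left(\frac{\log n}{\log\log n}\right)^2 ,
\]
while the FFT has $mK=n\log_2^2 n$. We do not know whether the remaining factor
can be removed. It disappears in the simpler model in which each operand is
perturbed separately.

Our lower bounds differ from earlier ones in three ways. First, they place no
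restriction on the constants, the depth, the memory or the conditioning of the
algorithm. Second, they charge only one relative error to each operation
$ay+bz$, so they cover fused multiply--add instructions and compensation
schemes. Finally, they hold for every unitary matrix with polynomially small
entries, and for algorithms that compute it only approximately.

The proof starts from Ailon's idea of following the entropy through the
computation. We treat the potential at each node as a free variable, choose it
by weighted least squares, and eliminate it in closed form. What remains is a
question about the orthogonal projection $\Pi$ onto the column space of a matrix
with $N$ columns and two nonzero entries per row. We show that the entrywise
absolute value of $\Pi$ has norm $O(\log N)$. This extends the localization
theorem for electrical flows of \citet{schild2018}, and may be useful
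elsewhere.

Section~\ref{sec:setup} defines the model; Section~\ref{sec:ls} develops the
least-squares formulation; Section~\ref{sec:construct} gives the algorithms;
Section~\ref{sec:lower} states the lower bounds; Section~\ref{sec:extension}
treats separately perturbed operands; and Section~\ref{sec:discussion} lists
open questions. Complete proofs are in the appendices.

\subsection{Notation}

Let $[n]:=\{1,\dots,n\}$, and let $e_s$ be the $s$-th standard basis vector.
For vectors, $\langle y,z\rangle:=\sum_s y(s)\overline{z(s)}$ and $\|y\|$ is the
Euclidean norm. For a matrix $X$, we write $\|X\|$ for the spectral norm,
$\|X\|_F$ for the Frobenius norm, $X_i$ for the $i$-th row viewed as a vector,
and $\absm{X}$ for the matrix with entries $|X_{ij}|$. Logarithms are natural
unless a base is shown. We write $a\lesssim b$ if $a\le Cb$ for all large $n$,
where $C$ depends at most on the exponent $\alpha$ of
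Assumption~\ref{as:flat}, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Problem setup}\label{sec:setup}

\subsection{Model}

A \emph{linear circuit} has nodes $1,\dots,N$, where $N=n+m$. The first $n$
nodes are the inputs, with values $y_s=x(s)$ for $x\in\C^n$. The other $m$ nodes
are \emph{gates}. A gate $g$ has two predecessors $g',g''<g$ and two constants
$a_g,b_g\in\C$, and its value is
\begin{equation}\label{eq:gate}
y_g=a_gy_{g'}+b_gy_{g''}.
\end{equation}
The outputs are $n$ distinct nodes $o(1),\dots,o(n)$. The circuit
\emph{computes} the matrix $T$ for which $(y_{o(i)})_{i\in[n]}=Tx$.

We use the standard model of rounded arithmetic \citep[Section 2.2]{higham2002}.
The inputs and constants are exact, and \eqref{eq:gate} is replaced by
\begin{equation}\label{eq:round}
\widehat y_g=(1+\delta_g)\,(a_g\widehat y_{g'}+b_g\widehat y_{g''}).
\end{equation}
We write $\widehat y\in\C^n$ for the computed output. Additions, subtractions,
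multiplications by constants and fused multiply--adds are all special cases of
a gate. Exact operations, such as sign changes or scalings by powers of two, can
be absorbed into the constants.

\subsection{The class of transforms}

The difficulty of a matrix $T$ will be measured by its average row entropy
\[
H(T):=\frac1n\sum_{i=1}^n\sum_{s=1}^n|T_{is}|^2
\log\frac{\|T_i\|^2}{|T_{is}|^2},
\]
where zero entries contribute zero. The unitary Fourier matrix, with entries
$n^{-1/2}e^{2\pi\mathrm{i}\,st/n}$, and the unitary Walsh--Hadamard matrix both
have $H=\log n$.

\subsection{Three measures of accuracy}

Each node $v$ has two vectors in $\C^n$ attached to it. The \emph{forward
vector} $\xi_v$ is defined by $y_v=\xi_v^\top x$. The \emph{backward vector}
$\eta_v$ is the change in the output when $1$ is added to the value of $v$ and
all later gates are recomputed exactly. For an input $s$, we have $\xi_s=e_s$
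and $\eta_s=Te_s$. For an output, $\xi_{o(i)}=T_i$ and $\eta_{o(i)}(i)=1$.

Expanding \eqref{eq:round} gives the familiar formula \citep{linnainmaa1976}
\begin{equation}\label{eq:first}
\widehat y=Tx+\sum_g\delta_g\,(\xi_g^\top x)\,\eta_g
+\text{terms of higher order in }\delta .
\end{equation}
Here and below, sums over $g$ run over gates and sums over $v$ run over all
nodes. We define the \emph{worst-case gain}, the \emph{mean-square gain} and the
\emph{total sensitivity} by
\[
A:=\max_{\|x\|=\|\lambda\|=1}\sum_g|\xi_g^\top x|\,|\langle\eta_g,\lambda\rangle|,
\qquad
K:=\frac1n\sum_g\|\xi_g\|^2\|\eta_g\|^2,
\qquad
S:=\frac1n\sum_g\|\xi_g\|\,\|\eta_g\| .
\]
The largest norm of the first-order term in \eqref{eq:first}, over unit vectors
$x$ and complex errors $|\delta_g|\le u$, equals $Au$. Thus $A$ is the best
constant in a bound $\|\widehat y-Tx\|\le(Au+O(u^2))\|x\|$.

\begin{proposition}\label{prop:measures}
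Every circuit has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $A\ge S/3$ and $mK\ge nS^2$.
\item Suppose that the $\delta_g$ are independent, with mean zero and
$\E|\delta_g|^2=u^2$, and that $x$ is independent of them with $\E xx^*=I$. Then
$n^{-1}\E\|\widehat y-Tx\|^2\ge Ku^2$, and the difference is $O(u^4)$ as
$u\to0$.
\end{enumerate}
\end{proposition}

See Appendix~\ref{app:prelim} for the proof. The inequality in part (2) holds
for every $u$, so our mean-square lower bounds do not depend on a first-order
approximation. By part (1), it suffices to bound $S$ from below.

\section{A Least-Squares Formulation}\label{sec:ls}

Section~\ref{sec:potential} bounds the entropy by the defects of an arbitrary
potential. Section~\ref{sec:project} chooses the potential by least squares and
estimates the residual.

\subsection{Potentials and their defects}\label{sec:potential}

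For $y\in\C^n$, define $\Omega(y)\in\C^n$ by
\[
\Omega(y)(s):=y(s)\log\frac{\|y\|}{|y(s)|},
\]
with $\Omega(y)(s):=0$ when $y(s)=0$. This is the map of \citet{kalton1979}. It
satisfies
\begin{equation}\label{eq:omega}
\Omega(cy)=c\,\Omega(y)\quad(c\in\C),\qquad
\Omega(e_s)=0,\qquad
\sum_{i=1}^n\langle\Omega(T_i),T_i\rangle=\frac n2H(T).
\end{equation}
We apply $\Omega$ to a matrix row by row.

A \emph{potential} assigns a vector $\omega_v\in\C^n$ to each node. Its
\emph{defect} is $d_s:=\omega_s$ at an input, and
$d_g:=\omega_g-a_g\omega_{g'}-b_g\omega_{g''}$ at a gate.

\begin{lemma}\label{lem:adjoint}
For every potential,
$\bigl|\sum_i\langle\omega_{o(i)},T_i\rangle\bigr|
\le\|T\|\sum_v\|\eta_v\|\,\|d_v\|$.
\end{lemma}

The proof is in Appendix~\ref{app:prelim}. The choice $\omega_v=\Omega(\xi_v)$
makes the left side equal to $nH(T)/2$, and is the circuit analogue of Ailon's
potential. It would give $S\gtrsim H(T)$ for unitary $T$ if
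$\|d_g\|\lesssim\|\xi_g\|$ held at every gate. Cancellation breaks this
inequality. At the gate $t'$ of Example~\ref{ex:kahan}, the ratio
$\|d_g\|/\|\xi_g\|$ has order $\log(1/\epsilon)$, and the size of the circuit
puts no limit on $\epsilon$.

\subsection{Projecting out the potential}\label{sec:project}

We therefore allow the potential to deviate from $\Omega(\xi_v)$. Given weights
$\gamma_v>0$, consider
\begin{equation}\label{eq:ls}
\min_{\omega}\ \sum_v\gamma_v^2\|\omega_v-\Omega(\xi_v)\|^2
+\sum_g\gamma_g^2\|a_g\omega_{g'}+b_g\omega_{g''}-\Omega(\xi_g)\|^2 .
\end{equation}
The defect at $g$ involves three unknown vectors, but it is the difference of
two residuals in \eqref{eq:ls}, each of which involves at most two.

Let $B$ be the $(N+m)\times N$ matrix with a row $\gamma_ve_v^\top$ for each
node and a row $\gamma_g(a_ge_{g'}+b_ge_{g''})^\top$ for each gate. Let $\Pi$ be
the orthogonal projection onto its column space. Let $\Xi$ be the $N\times n$
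matrix with rows $\xi_v$, and put $X:=B\Xi$. By the homogeneity of $\Omega$, the
objective in \eqref{eq:ls} equals $\|B\omega-\Omega(X)\|_F^2$. Hence
\begin{equation}\label{eq:reduced}
\text{the minimum in \eqref{eq:ls} equals }\|(I-\Pi)\,\Omega(X)\|_F^2,
\qquad\text{while}\qquad(I-\Pi)X=0 .
\end{equation}
It remains to show that $\Pi$ nearly commutes with $\Omega$. This takes two
steps.

\begin{lemma}[commutator bound]\label{lem:comm}
Let $R$ be a matrix with $\|R\|\le1$ and $\|\absm{R}\|\le\Lambda$, where
$\Lambda\ge e$. If $RX=0$, then
$\|R\,\Omega(X)\|_F\le e\log(\Lambda)\,\|X\|_F$.
\end{lemma}

Lemma~\ref{lem:comm} is a quantitative case of the commutator theorem of
\citet{rochberg1983}. We include its short proof in Appendix~\ref{app:prelim},
because we need the logarithmic dependence on $\Lambda$.

\begin{theorem}[localization]\label{thm:local}
Let $B$ be a complex matrix with $N\ge3$ columns and at most two nonzero entries
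in each row. The orthogonal projection $\Pi$ onto its column space satisfies
$\|\absm{\Pi}\|\le26\log N$.
\end{theorem}

Theorem~\ref{thm:local} is proved in Appendix~\ref{app:local}. When $B$ is the
weighted incidence matrix of a graph, \citet{schild2018} obtain $O(\log^2N)$,
and \citet{gurel2026} obtain $O(\log N)$ from the entropy dissipated by the heat
kernel. We follow the heat-kernel approach. The new difficulty is that the two
entries of a row may have unrelated moduli and phases. We control the moduli by
rescaling the columns through a convex program, as in \citet{marshall1968}. We
control the phases by replacing entropy with an $L_r$ norm for $r$ close to one.

\section{Algorithms}\label{sec:construct}

\subsection{A lattice method for small blocks}

We first show that compensation makes the worst-case error independent of the
dimension, if an exponential number of gates is allowed.

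\begin{theorem}[bounded gain]\label{thm:block}
There is an absolute constant $C_0$ such that every $d\times d$ unitary matrix,
$d\ge2$, is computed by a circuit with at most $d^{C_0d}$ gates and $A\le10$.
\end{theorem}

To see the idea, suppose that a row $z$ of the matrix has integer entries after
scaling. We compute $R_q=q^\top x$ for all $q$ in a large box of the integer
lattice, without regard to accuracy. Then $z^\top x=R_{p+z}-R_p$ for each $p$.
As in Example~\ref{ex:kahan}, the quantities $(R_{q+e_j}-R_q)-x(j)$ measure how
the error changes along lattice edges. Subtracting their sum along a path from
$p$ to $p+z$ removes the errors in the $R_q$ completely, and leaves only those
made in forming the differences. After averaging over $p$, almost all edges in
direction $j$ enter the output through the same vector, namely the $j$-th column
of the matrix. Their total effect is then that of a single relative perturbation
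of $x(j)$. Appendix~\ref{app:construct} gives the details.

\subsection{Large radix and averaging}

Using Theorem~\ref{thm:block} for the blocks of a large-radix FFT reduces the
worst-case gain. Averaging several copies of the ordinary FFT reduces the
mean-square gain.

\begin{proposition}\label{prop:upper}
Let $n=2^k$, and let $U$ be the unitary Fourier or Walsh--Hadamard matrix. The
radix-two FFT computes $U$ with $m=nk$ and $K=k$. Moreover:
\begin{enumerate}[label=(\arabic*)]
\item For every $j\in[k]$ and $d=2^j$, some circuit computes $U$ with
$m\le kn\,d^{C_0d}$ and $A\le10\lceil k/j\rceil$.
\item For every $\kappa\in[3,k]$, some circuit computes $U$ with
$m\le12nk^2/\kappa$ and $K\le\kappa$.
\end{enumerate}
\end{proposition}

See Appendix~\ref{app:construct} for the proof. Taking $d\asymp\sqrt{\log n}$ in
part (1) gives $m=n^{1+o(1)}$ and $A\lesssim\log n/\log\log n$.

\section{Optimality Guarantees}\label{sec:lower}

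Section~\ref{sec:assume} states the conditions on the matrix being computed, and
Section~\ref{sec:results} gives the lower bounds.

\subsection{Setup and assumptions}\label{sec:assume}

We consider a circuit that computes a matrix $T$ and is meant to compute a
unitary matrix $U$.

\begin{assumption}[flat target]\label{as:flat}
For a fixed $\alpha\in(0,1/2]$, all entries satisfy $|U_{is}|\le n^{-\alpha}$.
\end{assumption}

\begin{assumption}[approximate correctness]\label{as:close}
$\|T-U\|\le1/4$.
\end{assumption}

The Fourier matrix of any order and the Walsh--Hadamard matrix satisfy
Assumption~\ref{as:flat} with $\alpha=1/2$. For large $n$, the value
$\alpha=1/3$ covers the orthogonal cosine transform and the real form of the
Fourier matrix. Programs that work separately on real and imaginary parts are
therefore included. Assumption~\ref{as:close} allows inexact constants and
deliberate approximations. Neither assumption restricts the internal structure
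of the circuit.

\subsection{Lower bounds}\label{sec:results}

Our basic inequality holds without either assumption.

\begin{theorem}[sensitivity bound]\label{thm:sens}
If a circuit with $N\ge3$ nodes computes $T$, then
\[
H(T)\le19\,\|T\|\,\bigl(S+\|T\|\bigr)\log(27\log N).
\]
\end{theorem}

The last factor is necessary. For the Fourier matrix of order $d$, the circuit
of Theorem~\ref{thm:block} has $H=\log d$, $S\le30$ and
$\log\log N=O(\log d)$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{as:flat} and~\ref{as:close} hold. Then:
\begin{enumerate}[label=(\arabic*)]
\item The worst-case gain satisfies $A\gtrsim1+\log n/\log\log N$.
\item The size and the mean-square gain satisfy
$mK\gtrsim n(\log n/\log\log n)^2$.
\end{enumerate}
\end{theorem}

Together with Proposition~\ref{prop:upper}, this gives our answers to the two
questions of Section~\ref{sec:intro}.

\begin{corollary}\label{cor:main}
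Let $n=2^k$, and consider circuits that compute the unitary Fourier or
Walsh--Hadamard matrix.
\begin{enumerate}[label=(\arabic*)]
\item Uniformly over $M\ge n^2$,
\[
\min\{A:m\le M\}\asymp1+\frac{\log n}{\log\log M}.
\]
\item Uniformly over $\kappa\in[3,k]$,
\[
\frac{n\log^2n}{\kappa(\log\log n)^2}\lesssim\min\{m:K\le\kappa\}
\lesssim\frac{n\log^2n}{\kappa}.
\]
\end{enumerate}
\end{corollary}

The three results are proved in Appendix~\ref{app:main}. By
Theorem~\ref{thm:main}, a circuit with $K=O(\log n)$ has
$m\gtrsim n\log n/(\log\log n)^2$. In the other direction, a circuit with
$m=O(n(\log n)^{1-\beta})$ for some $\beta>0$ has root-mean-square error at
least of order $u(\log n)^{(1+\beta)/2}/\log\log n$. This exceeds the error of
the FFT by an unbounded factor, and no rescaling or compensation within the same
operation count avoids the loss.

\section{Extension: Separately Perturbed Operands}\label{sec:extension}

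In arithmetic without a guard digit \citep[Section 2.4]{higham2002}, the rule
\eqref{eq:round} is replaced by
\[
\widehat y_g=(1+\delta_g')\,a_g\widehat y_{g'}+(1+\delta_g'')\,b_g\widehat y_{g''}.
\]
Define $A^\circ$, $K^\circ$ and $S^\circ$ like $A$, $K$ and $S$, with the term
of each gate split into two terms in which $\xi_g$ is replaced by $a_g\xi_{g'}$
and by $b_g\xi_{g''}$. Cancellation is now charged in full, and the least-squares
step is unnecessary. The following result is essentially Ailon's entropy
argument carried over to circuits.

\begin{theorem}\label{thm:operand}
Every circuit satisfies $H(T)\le14\|T\|S^\circ$. Under Assumptions~\ref{as:flat}
and~\ref{as:close}, $A^\circ\gtrsim\log n$ and $mK^\circ\gtrsim n\log^2n$. The
radix-two FFT attains both orders.
\end{theorem}

The proof is in Appendix~\ref{app:operand}. A comparison with
Corollary~\ref{cor:main} shows that the two models have different optimal
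worst-case errors for polynomial-size algorithms, by a factor of order
$\log\log n$.

\section{Discussion}\label{sec:discussion}

We have determined the optimal worst-case accuracy of linear Fourier algorithms
in the standard model. We have also shown that the operation count of the FFT is
optimal, up to a factor $(\log\log n)^2$, among algorithms with the same
mean-square error. These are statements about the model \eqref{eq:round}. Actual
floating-point systems perform some subtractions exactly, and this can be used
to simulate higher precision \citep{dekker1971}. Our lower bounds do not apply
to analyses that use such facts. The lattice method is meant to show that the
bounds are sharp, and we do not propose it for practical use.

Several questions remain. First, we have not closed the gap in part (2) of
Corollary~\ref{cor:main}; in particular, we have not shown that $K=O(\log n)$
forces $m\gtrsim n\log n$. Second, we give no algorithm that matches the
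trade-off when $K$ is much larger than $\log n$. Finally, gates that combine
three or more operands with a single rounding lie outside the scope of
Theorem~\ref{thm:local}.

\appendix

\section{Preliminary results}\label{app:prelim}

\subsection{Proof of Proposition~\ref{prop:measures}}

\begin{proof}
Let $x$ and $\lambda$ be independent and uniform on $\{\pm n^{-1/2}\}^n$. For
$\xi\in\C^n$, the variable $Y=\xi^\top x$ satisfies $\E|Y|^2=\|\xi\|^2/n$ and
$\E|Y|^4\le3\|\xi\|^4/n^2$. By H\"older's inequality,
\[
\E|Y|\ge\frac{(\E|Y|^2)^{3/2}}{(\E|Y|^4)^{1/2}}\ge\frac{\|\xi\|}{\sqrt{3n}} .
\]
The same bound applies to $\langle\eta_g,\lambda\rangle$. Averaging the sum that
defines $A$ gives $A\ge S/3$. For a real circuit, this argument needs only real
inputs and real errors. The Cauchy--Schwarz inequality gives
$(nS)^2\le m\cdot nK$, which completes part (1).

Each computed output is a sum over directed paths from the inputs, and each path
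carries the product of $1+\delta_g$ over its gates. A path visits a gate at most
once, so $\widehat y$ has degree at most one in each $\delta_g$. The monomials
$\prod_{g\in G}\delta_g$ are orthogonal, with second moments $u^{2|G|}$. By
\eqref{eq:first}, those of degree one contribute
$u^2\sum_g\E|\xi_g^\top x|^2\|\eta_g\|^2=u^2nK$ to $\E\|\widehat y-Tx\|^2$.
Those of higher degree contribute a nonnegative amount of order $u^4$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:adjoint}}

\begin{proof}
Fix a coordinate $s$. The numbers $\omega_v(s)$ are the values obtained by
running the circuit on the zero input and adding $d_v(s)$ at each node $v$. By
linearity, $\omega_{o(i)}=\sum_v\eta_v(i)\,d_v$. Therefore
\[
\sum_i\langle\omega_{o(i)},T_i\rangle
=\sum_v\langle d_v,T^\top\overline{\eta_v}\rangle ,
\]
and the claim follows from $\|T^\top\overline{\eta_v}\|\le\|T\|\|\eta_v\|$.
\end{proof}

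\subsection{Proof of Lemma~\ref{lem:comm}}

\begin{proof}
For a matrix $X$ and $z\in\C$, let $X^{[z]}$ have entries
$X_{js}(\|X_j\|/|X_{js}|)^z$, with zero entries left equal to zero. Then
$X^{[0]}=X$, and the derivative at $z=0$ is $\Omega(X)$. Fix a matrix $W$ of the
same shape as $RX$ with $\|W\|_F=1$, and set
\[
\varphi(z):=\sum_{i,j}R_{ij}\sum_sX^{[z]}_{js}\,W^{[-z]}_{is}.
\]
This function is entire and bounded on the strip $|\re z|\le1$.

If $\re z=0$, the moduli of all entries are unchanged, so
$|\varphi(z)|\le\|R\|\|X\|_F\le\|X\|_F$. If $\re z=1$, then
$|X^{[z]}_{js}|\le\|X_j\|$ and $\sum_s|W^{[-z]}_{is}|=\|W_i\|$, so
\[
|\varphi(z)|\le\sum_{i,j}|R_{ij}|\,\|X_j\|\,\|W_i\|\le\Lambda\|X\|_F .
\]
The same bound holds for $\re z=-1$, with the roles of $X$ and $W$ exchanged.
Hadamard's three-lines theorem, applied to each half of the strip, gives
$|\varphi(z)|\le\Lambda^{|\re z|}\|X\|_F$. Cauchy's estimate on the circle of
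radius $1/\log\Lambda\le1$ then gives $|\varphi'(0)|\le e\log(\Lambda)\|X\|_F$.
On the other hand,
\[
\varphi'(0)=\sum_{i,s}(R\,\Omega(X))_{is}W_{is}-\sum_{i,s}(RX)_{is}\Omega(W)_{is},
\]
and the second sum vanishes. Maximizing over $W$ proves the lemma.
\end{proof}

\subsection{Consequences of the assumptions}

\begin{lemma}\label{lem:flat}
Under Assumptions~\ref{as:flat} and~\ref{as:close}, for all large $n$,
\[
\|T\|\le\tfrac54,\qquad H(T)\ge\tfrac\alpha2\log n,\qquad
S\ge\tfrac34,\qquad K\ge\tfrac9{16}.
\]
\end{lemma}

\begin{proof}
The first bound is immediate, and every row satisfies $\|T_i-U_i\|\le1/4$ and
$\|T_i\|\ge3/4$. If $|T_{is}|>2n^{-\alpha}$, then
$|T_{is}|\le2|T_{is}-U_{is}|$. Such entries therefore contribute at most $1/4$
to $\|T_i\|^2$, and the other entries contribute at least $9/16-1/4=5/16$. Since
all terms of $H(T)$ are nonnegative,
\[
H(T)\ge\frac5{16}\log\frac{9n^{2\alpha}}{64}\ge\frac\alpha2\log n
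\]
for large $n$. Next, $\|e_s-U_i\|\ge1-n^{-\alpha}>1/4$ for large $n$, so every
output is a gate. These $n$ gates have $\|\xi_g\|\ge3/4$ and $\|\eta_g\|\ge1$,
which gives the bounds on $S$ and $K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{app:local}

\begin{proof}
We begin with three reductions. First, append the rows of $\epsilon I$ to $B$.
The upper left block of the new projection is $B(B^*B+\epsilon^2I)^{-1}B^*$,
which tends to $\Pi$ as $\epsilon\to0$. We may therefore assume that, for each
column, some row is nonzero in that column only.

Second, multiplying a row by a number of modulus one does not change
$\absm{\Pi}$. We may thus write row $e$ as
\[
(Bf)_e=a_ef(x_e)-b_e\theta_ef(y_e),\qquad
a_e,b_e\ge0,\quad|\theta_e|=1,\quad x_e\ne y_e\in[N].
\]

Third, $\absm{\Pi}$ is symmetric with nonnegative entries. By continuity, it is
enough to bound $w^\top\absm{\Pi}\,w$ for unit vectors $w$ with positive
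entries. Fix such a $w$, and define a strictly positive probability distribution
on $[N]$ by
\[
\mu(x):=\frac12\sum_{e:\,x\in\{x_e,y_e\}}w_e^2 .
\]

The rest of the proof has four steps. Step I rescales the columns, Step II
expresses $\Pi$ through a heat kernel, Step III bounds the dissipation of that
kernel, and Step IV combines the estimates.

\medskip\noindent\textbf{\textit{Step I.}}
Consider the function
\[
h\mapsto\frac12\sum_e\bigl(a_eh(x_e)-b_eh(y_e)\bigr)^2-\sum_x\mu(x)\log h(x),
\qquad h\in(0,\infty)^N .
\]
Its quadratic part is positive definite by the first reduction, so it has a
minimizer $h$. Replace $B$ by $B\diag(h)$. This does not change $\Pi$, and we
keep the names $a_e,b_e$ for the rescaled coefficients. The first-order
condition at $x$, multiplied by $h(x)$, now reads
\begin{equation}\label{eq:balance}
\sum_{e:\,x_e=x}a_e(a_e-b_e)+\sum_{e:\,y_e=x}b_e(b_e-a_e)=\mu(x).
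\end{equation}
This condition is symmetric in the two ends of each row. After exchanging the
ends and adjusting the phase where necessary, we may assume $a_e\ge b_e$.
Summing \eqref{eq:balance} over $x$ gives
\begin{equation}\label{eq:drift}
\sum_e(a_e-b_e)^2=1 .
\end{equation}
Put $c_e:=a_eb_e$ and $\nabla_ef:=f(x_e)-\theta_ef(y_e)$. Expanding the squares
shows that
\[
|(Bf)_e|^2=c_e|\nabla_ef|^2+a_e(a_e-b_e)|f(x_e)|^2+b_e(b_e-a_e)|f(y_e)|^2 .
\]
By \eqref{eq:balance}, it follows that $B^*B=Q+D$, where $D:=\diag(\mu)$ and $Q$
is the positive semidefinite matrix with $f^*Qf=\sum_ec_e|\nabla_ef|^2$.
Finally, $(Bf)_e=b_e\nabla_ef+(a_e-b_e)f(x_e)$ and $b_e\le\sqrt{c_e}$, so
\begin{equation}\label{eq:split}
|(Bf)_e|\le\sqrt{c_e}\,|\nabla_ef|+(a_e-b_e)|f(x_e)| .
\end{equation}

\medskip\noindent\textbf{\textit{Step II.}}
Let $P_t:=D^{-1/2}\exp(-tD^{-1/2}QD^{-1/2})D^{-1/2}$. This matrix is Hermitian,
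$P_tDP_t=P_{2t}$, and $(Q+D)^{-1}=2\int_0^\infty e^{-2t}P_{2t}\,dt$. Write
$p_t^z$ for the $z$-th column of $P_t$. Then
\[
\Pi=B(Q+D)^{-1}B^*=2\int_0^\infty e^{-2t}\sum_z\mu(z)\,(Bp_t^z)(Bp_t^z)^*\,dt ,
\]
and the triangle inequality gives
\begin{equation}\label{eq:heat}
w^\top\absm{\Pi}\,w\le2\int_0^\infty e^{-2t}\sum_z\mu(z)
\Bigl(\sum_ew_e|(Bp_t^z)_e|\Bigr)^2dt .
\end{equation}

\medskip\noindent\textbf{\textit{Step III.}}
Fix $r\in(1,2]$, and let $J(\zeta):=|\zeta|^{r-2}\zeta$ with $J(0):=0$. This is
the gradient of $|\zeta|^r/r$ on $\C=\mathbb R^2$. Away from zero, the Hessian
of that function is at least $(r-1)|\zeta|^{r-2}I$. Integrating along a segment,
and using continuity when the segment contains zero, we obtain
\begin{equation}\label{eq:monotone}
\re\Bigl[(\zeta-\zeta')\,\overline{(J(\zeta)-J(\zeta'))}\Bigr]
\ge(r-1)\,|\zeta-\zeta'|^2\max(|\zeta|,|\zeta'|)^{r-2}
\end{equation}
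whenever $\zeta$ and $\zeta'$ are not both zero.

Fix $z$, write $p=p_t^z$ and $\sigma_e:=\max(|p(x_e)|,|p(y_e)|)$, and set
\[
\mathcal I_t(z):=\sum_{e:\,\sigma_e>0}c_e|\nabla_ep|^2\sigma_e^{r-2}.
\]
We have $D\,\partial_tp=-Qp$ and $J(\theta_e\zeta)=\theta_eJ(\zeta)$. Hence, by
\eqref{eq:monotone},
\[
\frac{d}{dt}\sum_x\mu(x)|p(x)|^r
=-r\sum_ec_e\re\Bigl[\nabla_ep\;\overline{\nabla_e(J\circ p)}\Bigr]
\le-r(r-1)\,\mathcal I_t(z).
\]
At $t=0$ we have $p=e_z/\mu(z)$, so the sum being differentiated starts at
$\mu(z)^{1-r}$. Integrating in $t$ gives
$\int_0^\infty\mathcal I_t(z)\,dt\le\mu(z)^{1-r}/(r-1)$. By concavity,
$\sum_z\mu(z)^{2-r}\le N^{r-1}$, and therefore
\begin{equation}\label{eq:dissipate}
\sum_z\mu(z)\int_0^\infty\mathcal I_t(z)\,dt\le\frac{N^{r-1}}{r-1}.
\end{equation}
The same calculation shows that $\sum_x\mu(x)|p_t^z(x)|^r\le\mu(z)^{1-r}$ for
every $r\in(1,2]$. Letting $r\downarrow1$, and using that $P_t$ is Hermitian, we
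get
\begin{equation}\label{eq:mass}
\sum_x\mu(x)|p_t^z(x)|\le1\quad\text{for all }z,\qquad
\sum_z\mu(z)|p_t^z(x)|\le1\quad\text{for all }x.
\end{equation}

\medskip\noindent\textbf{\textit{Step IV.}}
By the definition of $\mu$ and \eqref{eq:mass},
$\sum_ew_e^2\sigma_e\le2\sum_x\mu(x)|p(x)|\le2$. Since $\sum_ew_e^2=1$, Jensen's
inequality gives $\sum_{e:\,\sigma_e>0}w_e^2\sigma_e^{2-r}\le2$. Two
applications of the Cauchy--Schwarz inequality yield
\[
\Bigl(\sum_ew_e\sqrt{c_e}\,|\nabla_ep|\Bigr)^2\le2\,\mathcal I_t(z),\qquad
\Bigl(\sum_ew_e(a_e-b_e)|p(x_e)|\Bigr)^2\le2\sum_e(a_e-b_e)^2|p(x_e)| .
\]
By \eqref{eq:mass} and \eqref{eq:drift}, the $\mu$-average over $z$ of the last
expression is at most $2$. Together with \eqref{eq:split}, this gives
\[
\sum_z\mu(z)\Bigl(\sum_ew_e|(Bp_t^z)_e|\Bigr)^2
\le4\sum_z\mu(z)\,\mathcal I_t(z)+4 .
\]
Substituting into \eqref{eq:heat} and using \eqref{eq:dissipate}, we find
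$w^\top\absm{\Pi}\,w\le8N^{r-1}/(r-1)+4$. With $r=1+1/\log N$, the right side is
$8e\log N+4\le26\log N$.
\end{proof}

\section{Proofs for the algorithms}\label{app:construct}

\subsection{Proof of Theorem~\ref{thm:block}}

\begin{proof}
Let $U$ be the given matrix, and put $\nu:=d^2$ and $L:=32d^4$.

\medskip\noindent\textbf{\textit{Step I: an integer approximation.}}
Let $Z\in\mathbb Z^{d\times2d}$ be obtained by rounding each entry of
$\nu\,[\re U,\ \im U]$ to a nearest integer, so that $|Z_{ij}|\le\nu$. Write
$\tilde x:=(x,\mathrm{i}x)\in\C^{2d}$, and define $\widetilde U$ by
$\widetilde Ux:=Z\tilde x/\nu$. The entries of $E:=U-\widetilde U$ have modulus
at most $1/\nu$, so $\|E\|\le1/d$ and $\|\widetilde U\|\le2$. Since
$ZZ^\top/\nu^2=\re(\widetilde U\widetilde U^*)$, we also have $\|Z\|/\nu\le2$.

\medskip\noindent\textbf{\textit{Step II: lattice paths.}}
Define the boxes
\[
P:=\{0,\dots,L-1\}^{2d},\qquad
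P^-:=\{\nu,\dots,L-1-\nu\}^{2d},\qquad
P^+:=\{-\nu,\dots,L-1+\nu\}^{2d}.
\]
For each $i$, take the lattice path from $0$ to $Z_i$ that changes the
coordinates monotonically, one after another. It has $|Z_{ij}|$ steps in
direction $j$. Each uses an edge $\{q',q'+e_j\}$ with $\|q'\|_\infty\le\nu$; let
$\Gamma_{ij}$ be the set of these points $q'$. Set
\[
f_i(q,j):=\frac{\operatorname{sign}(Z_{ij})}{|P|}\,
\bigl|\{q'\in\Gamma_{ij}:q-q'\in P\}\bigr| .
\]
Then $f_i(q,j)=Z_{ij}/|P|$ for $q\in P^-$, $f_i(q,j)=0$ for $q\notin P^+$, and
$|f_i(q,j)|\le\nu/|P|$ everywhere. For arbitrary numbers $R_q$, telescoping
along the translate of the path by each $p\in P$ gives
\begin{equation}\label{eq:telescope}
\sum_{q,j}f_i(q,j)\,(R_{q+e_j}-R_q)=\frac1{|P|}\sum_{p\in P}(R_{p+Z_i}-R_p).
\end{equation}

\medskip\noindent\textbf{\textit{Step III: the circuit.}}
There are five groups of gates.
\begin{enumerate}[label=(\alph*)]
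\item For each $q\in\{-\nu,\dots,L+\nu\}^{2d}$, a separate chain of gates
computes $R_q:=q^\top\tilde x$.
\item One gate computes each of $G_{q,j}:=R_{q+e_j}-R_q$ for $q\in P^+$ and
$j\in[2d]$, and $Y_{i,p}:=R_{p+Z_i}-R_p$ for $i\in[d]$ and $p\in P$.
\item One gate computes each of $G_{q,j}-\tilde x(j)$ and $Y_{i,p}-Y_{i,0}$.
From these, chains of gates compute
\[
\Delta_i:=\frac1{|P|}\sum_{p\in P}(Y_{i,p}-Y_{i,0})
-\sum_{q,j}f_i(q,j)\bigl(G_{q,j}-\tilde x(j)\bigr).
\]
\item One gate computes each $V_i:=(Y_{i,0}+\Delta_i)/\nu$.
\item A chain of $d$ gates computes the partial sums of $(Ex)(i)$, and the
$i$-th output gate computes $V_i+(Ex)(i)$.
\end{enumerate}
In exact arithmetic, $G_{q,j}=\tilde x(j)$ and $Y_{i,p}=\nu(\widetilde Ux)(i)$.
Hence every gate in (c) has value zero, and the output is $Ux$. There are at
most $(35d^4)^{2d}$ lattice points and $O(d^2)$ gates for each, so the size is
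at most $d^{C_0d}$.

\medskip\noindent\textbf{\textit{Step IV: the gain.}}
Whatever values the gates in (b) take, the gates in (c) and (d) produce
\begin{equation}\label{eq:V}
\nu V_i=\frac1{|P|}\sum_{p\in P}Y_{i,p}
-\sum_{q,j}f_i(q,j)\bigl(G_{q,j}-\tilde x(j)\bigr).
\end{equation}
By \eqref{eq:telescope}, this does not depend on the values $R_q$. Thus the
gates in (a) have $\eta_g=0$. The gates in (c) have $\xi_g=0$. Neither group
contributes to $A$.

Fix unit vectors $x$ and $\lambda$. By \eqref{eq:V}, the gate $Y_{i,p}$ has
backward vector $e_i/(\nu|P|)$. These gates contribute
$\sum_i|(\widetilde Ux)(i)|\,|\lambda(i)|\le2$ in total. The gates $V_i$
contribute at most $2$ in the same way, and the output gates at most $1$. Each
partial sum in (e) has modulus at most $\sqrt d/\nu$, so the chains in (e)
contribute at most $\|\lambda\|_1\,d\sqrt d/\nu\le1$.

The gate $G_{q,j}$ has value $\tilde x(j)$ and backward vector
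$-(f_i(q,j)/\nu)_{i\in[d]}$. The gates with $q\in P^-$ contribute at most
\[
\frac1\nu\sum_j|\tilde x(j)|\,|(Z^\top\overline\lambda)(j)|
\le\|\tilde x\|\,\frac{\|Z\|}{\nu}\le2\sqrt2<3 .
\]
Those with $q\in P^+\setminus P^-$ contribute at most
\[
\|\tilde x\|_1\|\lambda\|_1\frac{|P^+|-|P^-|}{|P|}
\le2d\left[\Bigl(1+\frac1{16d^2}\Bigr)^{2d}-\Bigl(1-\frac1{16d^2}\Bigr)^{2d}\right]
\le2d\cdot\frac3{8d}<1 .
\]
Adding the contributions gives $A\le2+2+1+1+3+1=10$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

\begin{proof}
Up to a permutation of the outputs, the radix-two algorithm writes $U$ as a
product of $k$ unitary factors. Each factor acts by $2\times2$ unitary blocks on
the pairs of indices that differ in one binary digit, and different factors use
different digits. This gives $nk$ gates. All of them have
$\|\xi_g\|=\|\eta_g\|=1$, so $K=k$.

For part (1), group the factors into $\lceil k/j\rceil$ stages of at most $j$
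consecutive factors. Each stage is a direct sum of unitary blocks of order
between $2$ and $d$. Implement every block by Theorem~\ref{thm:block}, which
uses at most $kn\,d^{C_0d}$ gates in all. Fix unit vectors $x,\lambda$ and a
stage. Let $x'$ be the image of $x$ under the earlier stages, and $\lambda'$ the
image of $\lambda$ under the adjoint of the later stages. Both are unit vectors.
If $x'_b$ and $\lambda'_b$ are their restrictions to block $b$, the gates of the
stage contribute at most $10\sum_b\|x'_b\|\|\lambda'_b\|\le10$. Hence
$A\le10\lceil k/j\rceil$.

For part (2), let $R$ be the least power of two with $R\ge k/(\kappa-2)$, so
that $R\le6k/\kappa$. Run $R$ copies of the radix-two circuit, and average each
output over the copies by a balanced binary tree. This uses at most
$Rn(k+1)\le12nk^2/\kappa$ gates, all with $\|\xi_g\|=1$. The gates in the copies
have $\|\eta_g\|=1/R$ and contribute $k/R$ to $K$. At depth $l$ of the trees
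there are $2^ln$ gates with $\|\eta_g\|=2^{-l}$, which contribute $2^{-l}$.
Therefore $K\le k/R+2\le\kappa$.
\end{proof}

\section{Proofs of the lower bounds}\label{app:main}

\subsection{Proof of Theorem~\ref{thm:sens}}

\begin{proof}
Fix $\epsilon>0$, and put
\[
s_v:=\|\xi_v\|+\epsilon,\qquad t_v:=\|\eta_v\|+\epsilon,\qquad
\gamma_v:=\sqrt{t_v/s_v},\qquad\Sigma:=\sum_vs_vt_v,\qquad
\ell:=\log(27\log N).
\]
Form $B$, $\Pi$ and $X$ as in Section~\ref{sec:project}. Every row of $X$ has
the form $\gamma_v\xi_v$, and each node gives at most two rows. Thus
$\|X\|_F^2\le2\Sigma$.

Let $\omega$ be a minimizer of \eqref{eq:ls}, and denote its residuals by
\[
\rho_v:=\gamma_v\bigl(\omega_v-\Omega(\xi_v)\bigr),\qquad
\rho'_g:=\gamma_g\bigl(a_g\omega_{g'}+b_g\omega_{g''}-\Omega(\xi_g)\bigr).
\]
Put $\rho'_v:=0$ at the inputs, and let
$\rho:=\bigl(\sum_v\|\rho_v\|^2+\|\rho'_v\|^2\bigr)^{1/2}$. By
Theorem~\ref{thm:local}, $\|\absm{I-\Pi}\|\le1+26\log N\le27\log N$. So
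\eqref{eq:reduced} and Lemma~\ref{lem:comm}, with $R=I-\Pi$, give
\begin{equation}\label{eq:rho}
\rho\le e\ell\sqrt{2\Sigma}.
\end{equation}

Since $\Omega$ vanishes at the forward vectors of the inputs, the defect is
$d_v=(\rho_v-\rho'_v)/\gamma_v$ at every node. Using
$t_v/\gamma_v=\sqrt{s_vt_v}$, we obtain
\begin{equation}\label{eq:inner}
\sum_v\|\eta_v\|\,\|d_v\|
\le\sum_v\sqrt{s_vt_v}\,\bigl(\|\rho_v\|+\|\rho'_v\|\bigr)
\le\sqrt{2\Sigma}\,\rho .
\end{equation}
At an output $v=o(i)$ we have $t_v\ge1$, and hence $1/\gamma_v\le\sqrt{s_vt_v}$.
The outputs are distinct and $\|T_i\|\le\|T\|$, so
\begin{equation}\label{eq:outer}
\Bigl|\sum_i\langle\omega_{o(i)}-\Omega(T_i),T_i\rangle\Bigr|
\le\|T\|\sum_i\frac{\|\rho_{o(i)}\|}{\gamma_{o(i)}}
\le\|T\|\sqrt{\Sigma}\,\rho .
\end{equation}
Combining \eqref{eq:omega}, Lemma~\ref{lem:adjoint} and
\eqref{eq:rho}--\eqref{eq:outer} gives
\[
\frac n2H(T)\le(1+\sqrt2)\,\|T\|\sqrt{\Sigma}\,\rho
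\le(2+\sqrt2)\,e\,\ell\,\|T\|\,\Sigma .
\]
As $\epsilon\to0$, the quantity $\Sigma$ tends to
$nS+\sum_s\|Te_s\|\le n(S+\|T\|)$. The theorem follows because
$2(2+\sqrt2)e<19$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By Lemma~\ref{lem:flat}, $\|T\|(S+\|T\|)\le\frac54\cdot\frac83S$.
Theorem~\ref{thm:sens} and Lemma~\ref{lem:flat} then give
\[
S\ge\max\left\{\frac34,\ \frac{\alpha\log n}{128\log(27\log N)}\right\}.
\]
Part (1) follows from $A\ge S/3$. If $N\le n^2$, then
$S\gtrsim\log n/\log\log n$, and part (2) follows from $mK\ge nS^2$. If $N>n^2$,
then $mK\ge\frac9{16}(n^2-n)$ by Lemma~\ref{lem:flat}, which is stronger than
part (2).
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

\begin{proof}
Both lower bounds follow from Theorem~\ref{thm:main}, where in part (1) we use
$N\le2M$. The upper bound in part (2) is Proposition~\ref{prop:upper}(2). For
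the upper bound in part (1), apply Proposition~\ref{prop:upper}(1) with
$j:=\min\{k,\lfloor\frac12\log_2\log M\rfloor\}$. For large $n$ we have $j\ge1$
and $d\le\sqrt{\log M}$. Consequently $d^{C_0d}\le M^{1/3}$ and $kn\le M^{2/3}$,
so the circuit has at most $M$ gates. Its gain satisfies
$A\le10\lceil k/j\rceil\lesssim1+\log n/\log\log M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:operand}}\label{app:operand}

\begin{proof}
Let $y,z\in\C^n$. Apply Lemma~\ref{lem:comm} with $R=(1,1,-1)/\sqrt3$,
$\Lambda=e$, and the matrix $X$ with rows $y$, $z$ and $y+z$. Since
$\|X\|_F\le\sqrt2(\|y\|+\|z\|)$, we obtain the quasi-additivity estimate of
\citet{kalton1979} in the form
\[
\|\Omega(y+z)-\Omega(y)-\Omega(z)\|\le\sqrt6\,e\,(\|y\|+\|z\|)\le7(\|y\|+\|z\|).
\]
The potential $\omega_v=\Omega(\xi_v)$ therefore has zero defect at the inputs
and satisfies $\|d_g\|\le7(\|a_g\xi_{g'}\|+\|b_g\xi_{g''}\|)$ at the gates. By
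Lemma~\ref{lem:adjoint} and \eqref{eq:omega}, $nH(T)/2\le7\|T\|\,nS^\circ$.

The proof of Proposition~\ref{prop:measures}(1), applied to the $2m$ operands,
gives $A^\circ\ge S^\circ/3$ and $2mK^\circ\ge n(S^\circ)^2$. The two lower
bounds now follow from Lemma~\ref{lem:flat}.

In the radix-two circuit all constants have modulus $1/\sqrt2$, so $m=nk$ and
$K^\circ=k$. In the notation of the proof of Proposition~\ref{prop:upper}, a
$2\times2$ block contributes
$\|x'_b\|_1\|\lambda'_b\|_1/\sqrt2\le\sqrt2\,\|x'_b\|\|\lambda'_b\|$ to the sum
that defines $A^\circ$. Summing over blocks and factors gives
$A^\circ\le\sqrt2\,k$.
\end{proof}

\end{document}
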